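# Jets along the diagonal and Esnault's question on symmetric differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Esnault asked whether a smooth complex projective variety with infinite fundamental group has a nonzero symmetric differential. We prove this when the group has an acylindrically hyperbolic quotient, in particular when it is Gromov hyperbolic, and when it does not have property (T). If such a quotient is generically large, the cotangent bundle is big. For every infinite fundamental group we prove that the cotangent bundle is pseudoeffective.

## 1. Introduction

Let $X$ be a smooth connected complex projective variety. A *symmetric differential* is a section of $S^j\Omega_X$ with $j>0$. Esnault asked whether $X$ has a nonzero one whenever $\pi_1(X)$ is infinite.

**Previous results.** Brunebarbe, Klingler and Totaro [BKT], building on work of Arapura, Katzarkov and Zuo, proved this when $\pi_1(X)$ has a finite-dimensional linear representation with infinite image. See [De] for the quasi-projective extension. They also proved that $\Omega_X$ is big under curvature or Hodge-theoretic hypotheses. The linear hypothesis is a real restriction: Hu and Wu [HW] recently constructed projective surfaces whose fundamental group is infinite and has no nontrivial linear representation.

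Without linearity, the known results concern other tensors. Brunebarbe and Campana [BC] obtain a section of some $S^j\Omega_X^p$, with no control on $p$. Mok [M2] and the preprint [OA] obtain fibrations and positivity of canonical bundles. Pseudoeffectivity of $\Omega_X$ was known in special cases, such as elliptic surfaces [HP].

**New results.** By Campana and Kollár [Ca, Ko], a surjection $\rho:\pi_1(X)\to\Gamma$ has a *Shafarevich map* $X\dashrightarrow B$. This is a dominant rational map with connected fibres. It contracts an irreducible subvariety through a very general point exactly when the fundamental group of its normalisation has finite image in $\Gamma$. One calls $\rho$ *generically large* if $\dim B=\dim X$.

**Theorem A.** *Suppose that $\Gamma$ is acylindrically hyperbolic, and let $n=\dim B\ge1$. There is $c>0$ such that*
$$\sum_{j\le m}h^0(X,S^j\Omega_X)\ge c\,m^{2n}\qquad\text{for all large }m.$$
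*In particular $X$ has nonzero symmetric differentials. If $\rho$ is generically large, then $\Omega_X$ is big.*

**Theorem B.** *If $\pi_1(X)$ is infinite, there is a line bundle $A$ with $H^0(X,S^j\Omega_X\otimes A)\ne0$ for infinitely many $j$. Hence $\mathcal O_{\mathbb P(\Omega_X)}(1)$ is pseudoeffective.*

**Theorem C.** *If $\pi_1(X)$ does not have Kazhdan's property (T), then $X$ has a nonzero symmetric differential.*

Acylindrically hyperbolic groups include all non-elementary hyperbolic and relatively hyperbolic groups [Os]. An infinite Kähler group is never virtually cyclic, so Theorem A settles Esnault's question for hyperbolic fundamental groups. It also shows that $\Omega_X$ is big whenever $X$ is homotopy equivalent to a closed negatively curved manifold. For surfaces with $\rho$ generically large, it gives the Green–Griffiths–Lang conjecture through the theorems of Bogomolov and McQuillan [Mc].

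Theorem B reduces Esnault's question to the nonvanishing conjecture of Höring and Peternell [HP]. We do not settle the question for all groups. It remains open for infinite Kazhdan groups with no acylindrically hyperbolic quotient and no infinite linear quotient.

**Method.** Adachi [Ad] described the holomorphic functions on $(\mathbb D\times\mathbb D)/\Gamma$ by expanding them along the compact diagonal. The leading coefficients are differentials on $\mathbb D/\Gamma$, and minimal $L^2$ extension of jets recovers the functions. Lee and Seo [LS] extended this to ball quotients.

We run this correspondence backwards, on $(M\times M)/\Gamma$ for a general covering $M$. The number of conditions imposed by vanishing along the diagonal bounds from below the number of twisted symmetric differentials. With a twist $L^k$, we show that vanishing to order about $k\lambda$ imposes at least $c\,k^{2n}\lambda^{2n}$ conditions. The twist accounts for only $O(k^{2n}\lambda^{2n-1})$ of them. The main tool is a Harnack principle for spaces of minimal jet extensions (Lemma 3).

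Counting $L^2$ sections on a formal neighbourhood goes back to Napier and Ramachandran [NR]. The proof of Theorem C is independent of the rest and adapts a strategy of [M2] and [OA].

## 2. Sections on the square of a covering

In §§2, 3 and 5 we fix the following data.

- $M$ is a connected complex manifold of dimension $n\ge1$.
- $\Gamma$ is an infinite group acting on $M$ holomorphically, faithfully, properly discontinuously and cocompactly. Finite stabilisers are allowed.
- $\pi:M\to\mathbb P^d$ is an invariant holomorphic map with discrete fibres, and $L=\pi^*\mathcal O(1)$.
- $\mathcal F$ is a relatively compact open fundamental domain. Its translates are disjoint and cover $M$ up to a null set.

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

The bundle $L$ has an invariant metric of positive curvature. Indeed, over each small open subset of $\mathbb P^d$ there is an invariant strictly plurisubharmonic (psh) function. Glue these with a partition of unity on $\mathbb P^d$. The resulting function $u$ has $dd^cu>0$ on $\ker d\pi$, so $\pi^*\omega_{FS}+\varepsilon\,dd^cu>0$ for small $\varepsilon$.

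Invariant metrics are complete and have bounded geometry. By the $L^2$ estimates [D1], after replacing $L$ by a power, the Hilbert space $\mathcal H_1$ of $L^2$ holomorphic sections of $L$ separates points and generates 1-jets. Keep its inner product, and rescale the metric of $L$ so that $\sum|t_j|^2\equiv1$ for an orthonormal basis $(t_j)$. The new curvature $\omega$ is the invariant Kähler form induced by $M\to\mathbb P(\mathcal H_1^*)$. Integrals are taken against $\omega^n$.

By the sub-mean value inequality, an $L^2$ holomorphic section $t$ tends to $0$ at infinity, and $\sum_\gamma|t(\gamma z)|^2$ is bounded in $z$.

For $y\in M$, let $e_y\in\mathcal H_1$ be a unit vector with $|e_y(y)|=1$. Then $|e_y(z)|$ is the cosine of the Fubini–Study angle between $y$ and $z$. Thus $|e_y|^2\le e^{-c\,\mathrm{dist}(\cdot,y)^2}$ near $y$, with $c$ independent of $y$. Outside any neighbourhood of $y$ we have $\sup|e_y|<1$.

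Fix $k_0\ge2$ with $(k_0-2)\omega+\operatorname{Ric}\omega\ge0$. Let $\mathcal H$ be the Hilbert space of $L^2$ holomorphic sections of $L^{k_0}$. It is a unitary representation of $\Gamma$. It is infinite-dimensional, because its Bergman function is positive and invariant while each section tends to $0$ at infinity.

Let $V_k$ be the Hilbert space of equivariant holomorphic sections $s$ of $L^k\otimes\mathcal H$ on $M$, with $\|s\|^2=\int_{\mathcal F}|s|^2$. Such an $s$ is a diagonally invariant section $s(z,w)$ of $L^k\boxtimes L^{k_0}$ on $M\times M$. Let $V_k^l$ be the closed subspace of sections vanishing to order at least $l$ along the diagonal. Put
$$h_j(k)=\dim H^0(M,S^j\Omega_M\otimes L^k)^\Gamma<\infty .$$
The conormal bundle of the diagonal is $\Omega_M$. Taking leading Taylor coefficients therefore gives
$$\dim V_k^j/V_k^{j+1}\le h_j(k+k_0).\tag{1}$$

**Lemma 1.** *There are constants $C,c>0$ with the following properties.*

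*(a) $\sup|s|^2\le Ck^n\|s\|^2$ for all $s\in V_k$.*

*(b) For $y\in\mathcal F$ and $k\ge k(y)$, the evaluation map $V_k\to L^k_y\otimes\mathcal H$ has a right inverse of norm at most $(ck^n)^{-1/2}$.*

*Proof.* Part (a) is the sub-mean value inequality on balls of radius comparable to $k^{-1/2}$.

For (b), given $v\in\mathcal H$, form the Poincaré series $s_v=\sum_\gamma\gamma(e_y^k\otimes v)$. Choose a small ball in $\mathcal F$ around $y$, and $\theta<1$ with $|e_y|\le\theta$ outside it. On $\mathcal F$, the terms with $\gamma\ne1$ have total norm $O(\theta^{k-2})|v|$. Hence $v\mapsto s_v(y)$ differs from a unitary map by $o(1)$ in operator norm. The Gaussian bound gives $\|s_v\|^2\le C'k^{-n}|v|^2$ for large $k$, with $C'$ independent of $y$. ∎

**Proof of Theorem B.** Take for $M$ the universal cover of $X$. By Lemma 1(b), some $V_k$ is infinite-dimensional. Since $\bigcap_lV_k^l=0$, inequality (1) shows that $h_j(k+k_0)\ne0$ for infinitely many $j$. ∎

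## 3. Jets at one point

Fix a point $x\in M$ lying on no irreducible compact analytic subset of positive dimension. Choose a coordinate unit ball centred at $x$.

For an integer $\lambda\ge1$, let $\mathcal U_\lambda$ be the set of $\omega$-psh functions $u\le0$ on $M$ with $u\le\lambda\log|z|^2+O(1)$ near $x$. By the Schwarz lemma, on the unit ball
$$u\le\lambda\log|z|^2+C\qquad(u\in\mathcal U_\lambda),\tag{2}$$
with $C$ independent of $u$ and $\lambda$. By compactness for psh functions, the elements of $\mathcal U_\lambda$ therefore tend to $-\infty$ uniformly on compact sets as $\lambda\to\infty$.

**Lemma 2.** *Each $\mathcal U_\lambda$ contains a function that is bounded outside every neighbourhood of $x$. Moreover, $\mathcal H$ generates jets of every order at $x$.*

*Proof.* Let $\psi_\lambda=\log\sum|t_j|^2$, where the sum runs over an orthonormal basis of the sections in $\mathcal H_1$ vanishing to order at least $\lambda$ at $x$. This subspace has finite codimension, so $\psi_\lambda\to0$ at infinity. Thus $\psi_\lambda\in\mathcal U_\lambda$, and its polar set is compact and analytic. By the choice of $x$, the point $x$ is isolated in that set. For the first assertion, keep $\psi_\lambda$ on a small ball around $x$ and use $\max(\psi_\lambda,-C')$ outside it, with $C'$ large.

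For the second, cut off a local holomorphic section of $L^{k_0}$ with a prescribed $m$-jet, inside a ball where $x$ is the only pole of $\psi_{m+n}$. Correct it by solving $\bar\partial$ with weight $e^{-\psi_{m+n}}$ [D1]. This is possible because $k_0\omega+\operatorname{Ric}\omega+dd^c\psi_{m+n}\ge\omega$. The correction is $L^2$ and vanishes to order greater than $m$ at $x$. ∎

Let $P_m(z)$ be the orthogonal projection of $\mathcal H$ whose kernel consists of the sections with zero $m$-jet at $z$. Its range is the space of minimal $L^2$ extensions of $m$-jets at $z$.

**Lemma 3 (Harnack principle).** *Let $F\subset\Gamma$ be finite and $0<\theta<1$. There is an integer $K\ge2$ with the following property. For every large $m$, there is an orthogonal projection $\Pi$ of $\mathcal H$ of rank $D=\binom{m+n}{n}$ such that*
$$\|(1-P_{Km}(x))\,h\Pi h^{-1}\|_2^2\le2\theta D\qquad\text{for all }h\in F.$$

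*Proof.* For $s_1,\dots,s_D\in\mathcal H$, the Wronskian $W=j^ms_1\wedge\dots\wedge j^ms_D$ is a holomorphic section of
$$\det J^m(L^{k_0})=L^{k_0D}\otimes K_M^{mD/(n+1)}.$$
The induced invariant metric has curvature at most $C_1mD\,\omega$, with $C_1>0$ independent of $m\ge1$.

Let $w(z)$ be the supremum of $|W(z)|$ over unit vectors $s_i$. This function is continuous and invariant, and $w(x)>0$ by Lemma 2. Wherever $w(z)>0$, the projection $P_m(z)$ has rank $D$, and
$$|W(z)|=w(z)\,\|P_m(z)s_1\wedge\dots\wedge P_m(z)s_D\|.\tag{3}$$
Let $z_m\in\overline{\mathcal F}$ be a maximum point of $w$. Put $\Pi=P_m(z_m)$, so that $\Pi_h:=h\Pi h^{-1}=P_m(hz_m)$.

Choose $\lambda_0$ so that every $u\in\mathcal U_{\lambda_0}$ is at most $-1$ on $F\overline{\mathcal F}$. Choose $K$ with $\theta(K-1)\ge C_1\lambda_0$, and put $Q=1-P_{Km}(x)$. Let $v_1,\dots,v_D$ be an orthonormal eigenbasis of $\Pi_hQ\Pi_h$ on the range of $\Pi_h$, with eigenvalues $1\ge\tau_1\ge\dots\ge\tau_D\ge0$.

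Suppose that $\tau_r\ge\theta$ for some $r\ge\theta D$. Define unit vectors
$$s_i=Qv_i/\sqrt{\tau_i}\quad(i\le r),\qquad s_i=v_i\quad(i>r).$$
For $i\le r$, we have $\Pi_hs_i=\sqrt{\tau_i}\,v_i$, and $j^ms_i$ vanishes to order at least $(K-1)m$ at $x$. So $W$ is nonzero by (3), and it vanishes to order at least $r(K-1)m$ at $x$. Hence
$$u=\frac1{C_1mD}\log\frac{|W|^2}{w(z_m)^2}\in\mathcal U_{\lambda_0}.$$
But (3) gives $u(hz_m)\ge(\log\theta)/(C_1m)$, which exceeds $-1$ for large $m$. This is a contradiction.

Thus fewer than $\theta D$ eigenvalues are at least $\theta$, and $\|Q\Pi_h\|_2^2=\sum\tau_i\le2\theta D$. ∎

The next lemma is a noncompact version of a volume formula for envelopes; compare [RW].

**Lemma 4.** *For each $\lambda$ there are a compact set $A\subset M$ and $\varepsilon>0$ such that $\int_A\omega^n\ge\lambda^n/2$ and $u\le-\varepsilon$ on $A$ for all $u\in\mathcal U_\lambda$.*

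*Proof.* Let $\varphi$ be the upper semicontinuous regularisation of $\sup\mathcal U_\lambda$. It belongs to $\mathcal U_\lambda$ by (2), and it is bounded outside every neighbourhood of $x$ by Lemma 2. It suffices to show that the open set $O=\{\varphi<0\}$ has volume at least $\lambda^n$. We may assume that its volume is finite.

The measures $\mu_j=(\omega+dd^c\varphi)^j\wedge\omega^{n-j}$ are well defined, and $\mu_n(\{x\})\ge\lambda^n$ by comparison of Lelong numbers [D2, Ch. III].

We first check that $\mu_j\ge\mu_0$ on $\{\varphi=0\}$. At a density point $z$ of this set, consider the functions $r^{-2}\varphi(z+r\,\cdot)$. They are nonpositive and uniformly quasi-psh, and they vanish on sets of asymptotically full measure. So they tend to $0$ in $L^1_{loc}$ as $r\to0$. By Lebesgue differentiation, the absolutely continuous part $(dd^c\varphi)_{ac}$ vanishes almost everywhere on $\{\varphi=0\}$. Local mollification, Bedford–Taylor convergence and Fatou's lemma give $\mu_j\ge(\omega+(dd^c\varphi)_{ac})^j\wedge\omega^{n-j}$. This proves the inequality.

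Let $\chi_\nu\uparrow1$ be finite partial sums of a $\Gamma$-periodic partition of unity with compact supports. Then $\pm dd^c\chi_\nu\le C\omega$, and each compact set lies in $\{\chi_\nu=1\}$ for large $\nu$. For large $\nu$,
$$\Big|\int\chi_\nu(\mu_j-\mu_{j-1})\Big|=\Big|\int\varphi\,dd^c\chi_\nu\wedge(\omega+dd^c\varphi)^{j-1}\wedge\omega^{n-j}\Big|\le C'\mu_{j-1}(O\cap\operatorname{supp}d\chi_\nu).$$
If $\mu_i(O)<\infty$ for all $i<j$, it follows that $\int\chi_\nu(\mu_j-\mu_0)\to0$. Since $\mu_j\ge\mu_0$ outside $O$, we get $\mu_j(O)\le\mu_0(O)$. By induction, $\mu_0(O)\ge\mu_n(O)\ge\lambda^n$. ∎

## 4. A packing lemma

Say that a group $\Gamma$ has the *packing property* if there are subsets $S_1,S_2,S_3\subset\Gamma$, a finite set $F\subset\Gamma$ and a number $N_0$ such that:

- **(P1)** For each $i$ there are $h,h'\in F$ with $\Gamma=h^{-1}S_i\cup h'^{-1}S_i$.
- **(P2)** For each finite $U\subset\Gamma$ there are an index $i$ and a subset $U'\subset U$ with $|U'|\ge|U|/12$, such that no element lies in $uS_i$ for more than $N_0$ elements $u\in U'$.

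The property passes to quotients by finite normal subgroups. One takes images, lifts $U$, and multiplies $N_0$ by the order of the kernel.

The following lemma is in the spirit of a lemma of Benjamini and Schramm [BS] on finite planar sets.

**Lemma 5.** *Acylindrically hyperbolic groups have the packing property.*

*Proof.* By [Os, Theorems 1.1 and 1.2], $\Gamma$ has a hyperbolic Cayley graph, possibly not locally finite, on which it acts acylindrically, and it contains three independent loxodromic elements $a_1,a_2,a_3$. Acylindricity means that for each $\epsilon$ there are $R,N$ such that, for any two points at distance at least $R$, at most $N$ elements move both by at most $\epsilon$.

Write $|g|$ for word length, and $(g,g')=\frac12(|g|+|g'|-|g^{-1}g'|)$. Fix an integer $\delta\ge1$ such that
$$(g,g'')\ge\min\{(g,g'),(g',g'')\}-\delta$$
always holds. Let the integer $C_0$ bound $(a_i^p,a_j^q)$ for $i\ne j$ and $p,q\ge0$. Put $C=C_0+2\delta$. Take integer acylindricity constants $R>C$ and $N$ for $\epsilon=4C+4\delta$, and put $t=R+3\delta$.

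Let $f_i$ be a large power of $a_i$. Define $S_i\subset S_i'\subset S_i''$ by the conditions
$$(g,f_i)\ge t,\qquad(g,f_i)\ge t-\delta,\qquad(g,f_i)\ge t-2\delta$$
respectively. Take the power so large that $S_i$ contains all vertices in a neighbourhood of the attracting point of $a_i$. The sets $S_i''$ are pairwise disjoint, since $t-3\delta>C_0$.

*Proof of (P1).* Choose $b\in\Gamma$ and a neighbourhood $O$ of the repelling point of $a_i$ with $O\cap bO=\emptyset$. By north–south dynamics, some power $h$ of $a_i$ maps $\Gamma\setminus O$ into $S_i$. Take $h'=hb^{-1}$.

*Proof of (P2).* Each $u$ satisfies $(u^{-1},f_i)\le C_0+\delta$ for at least two indices $i$. After renumbering, this holds for $i=1,2$ on a subset $U_1\subset U$ with $|U_1|\ge|U|/3$. From now on $i\in\{1,2\}$.

If $u\in U_1$ and $(g,f_i)>C$, then $(u^{-1},g)\le C$. The identity
$$(ug,ug')=|u|+(g,g')-(u^{-1},g)-(u^{-1},g')$$
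therefore gives
$$(ug,ug')\le|u|+(g,g'),\tag{4}$$
$$(ug,ug')\ge|u|+(g,g')-2C.\tag{5}$$
Here (4) always holds. Inequality (5) holds if $u\in U_1$ and each of $g,g'$ either equals $1$ or has product greater than $C$ with $f_1$ or $f_2$.

*Claim 1. Given $v$, $i$ and $p$, at most $N$ elements $u\in U_1$ satisfy $|u|=p$ and $v\in uS_i''$.*

Let $e$ be the vertex with $|e|=R$ on a geodesic from $1$ to $f_i$. Then $(e,g)\ge R-\delta$ for $g\in S_i''$. By (5), each such $u$ satisfies
$$(u,v)\ge p-2C,\qquad(ue,v)\ge p+R-\delta-2C.$$
Also $|ue|\le p+R$. For two such elements $u,u'$, hyperbolicity now shows that $d(u,u')$ and $d(ue,u'e)$ are at most $4C+4\delta$. So $u^{-1}u'$ moves both $1$ and $e$ by at most $\epsilon$. This proves the claim.

*Claim 2. For finite $T\subset\Gamma$, at most $C'|T|$ elements $u\in U_1$ have both $uS_1'$ and $uS_2'$ meeting $T$, where $C'=4N(t+2C)$.*

For $p\in\mathbb Z$, consider partitions of $T$ in which distinct elements of one block have product at least $p$. Let $\nu(p)$ be the least number of blocks in such a partition. The function $\nu$ is nondecreasing and at most $|T|$.

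Let $b_p$ count the elements $u$ in the claim with $|u|=p$. Take an optimal partition for $p+t$. For each such $u$, a block meeting $uS_i'$ lies in $uS_i''$, by (4). Choose one such block for $i=1$ and one for $i=2$, and join these two distinct blocks by an edge.

By Claim 1, the resulting multigraph has degrees at most $2N$. It therefore has at least $b_p/(4N)$ disjoint edges. Merge the two ends of each of these edges. By (5), the new partition is admissible for $p-2C$. Hence
$$b_p\le4N\big(\nu(p+t)-\nu(p-2C)\big).$$
Summing over $p$ proves the claim.

Put $q=6C'$. Call $u\in U_1$ *heavy* if each of $uS_1'$ and $uS_2'$ contains at least $q$ elements of $U_1$. Form a random subset $T\subset U_1$ by keeping each element independently with probability $1/q$. For heavy $u$, both sets meet $T$ with probability at least $(1-\exp(-1))^2>1/3$. By Claim 2, the number of heavy elements is at most $3C'|U_1|/q=|U_1|/2$.

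So there are an index $i$ and a subset $U'\subset U_1$ with $|U'|\ge|U_1|/4$, such that $|uS_i'\cap U_1|<q$ for all $u\in U'$.

Fix $v$. Among the elements $u'\in U'$ with $v\in u'S_i$, let $u$ be a shortest one. By Claim 1, at most $N(t+2C)$ of them have $|u'|<|u|+t+2C$. Each of the others satisfies $(u',v)\ge|u|+t$ by (5), and so lies in $uS_i'$ by (4). There are fewer than $q$ of those. Thus (P2) holds with $N_0=q+N(t+2C)$. ∎

## 5. Counting conditions along the diagonal

**Theorem 6.** *In the setting of §2, suppose that $\Gamma$ has the packing property and that a point $x$ as in §3 exists. Then $\sum_{j<l}h_j(0)\ge c\,l^{2n}$ for some $c>0$ and all large $l$.*

*Proof.* For $S\subset\Gamma$, let $E(S)$ be multiplication by the indicator function of $S\mathcal F$ on $L^2(M,L^{k_0})$. Then $\gamma E(S)\gamma^{-1}=E(\gamma S)$. Extend projections of $\mathcal H$ by zero on $\mathcal H^\perp$.

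Apply Lemma 3 to the set $F$ in (P1), with $\theta=1/16$, to obtain $K$. Fix $\lambda$, and take $A$ and $\varepsilon$ from Lemma 4. For large $k$, put
$$m=k\lambda,\qquad l=(K+1)m,\qquad D=\tbinom{m+n}{n},\qquad P=P_{Km}(x).$$
Note that $K$ does not depend on $\lambda$, and that $\operatorname{rk}P\le K^nD$.

**Step 1: $P$ has large mass on each $S_i$.** By (P1), some $h\in F$ satisfies
$$\|E(S_i)\Pi_h\|_2^2=\|E(h^{-1}S_i)\Pi\|_2^2\ge D/2,$$
where $\Pi_h=h\Pi h^{-1}$. Lemma 3 then gives
$$\|E(S_i)P\|_2\ge\|E(S_i)P\Pi_h\|_2\ge\sqrt{D/2}-\sqrt{D/8}=\sqrt{D/8}.\tag{6}$$

**Step 2: vanishing along the diagonal forces smallness on $A$.** Let $s\in V_k^l$. For $|\alpha|<m$, the element $\partial_z^\alpha s(x,\cdot)$ of $\mathcal H$ vanishes to order greater than $Km$ at $x$, so $P$ kills it. Thus $z\mapsto Ps(z)$ vanishes to order at least $k\lambda$ at $x$. Unless it is identically zero,
$$k^{-1}\log\big(|Ps|^2/\sup|s|^2\big)\in\mathcal U_\lambda .$$
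Lemmas 1(a) and 4 give
$$|Ps(z)|\le\eta_k\|s\|\quad(z\in A),\qquad\text{where }\eta_k^2=Ck^ne^{-\varepsilon k}\to0.\tag{7}$$

**Step 3: a lower bound for the codimension.** Fix $y\in\mathcal F$, and identify $L_y^k\otimes\mathcal H$ isometrically with $\mathcal H$. Let $\mathrm{ev}_1$ and $\mathrm{ev}_2$ be evaluation at $y$ on $V_k^l$ and on its orthogonal complement in $V_k$. Put $R_a(y)=\mathrm{ev}_a\mathrm{ev}_a^*$. Then
$$\operatorname{codim}V_k^l=\int_{\mathcal F}\operatorname{tr}R_2(y).$$
For large $k$, Lemma 1(b) gives $R_1+R_2\ge ck^n$. Let $G$ be the spectral projection of $R_1$ for $[0,1]$. Then $GR_2G\ge(ck^n-1)G$, so
$$\operatorname{tr}R_2\ge(ck^n-1)\operatorname{rk}G.\tag{8}$$

Consider the finite set $U_y=\{u\in\Gamma:u^{-1}y\in A\}$. For $u\in U_y$, put $P_u=uPu^{-1}$. By equivariance, $|P_us(y)|=|Ps(u^{-1}y)|$, so (7) gives $P_uR_1P_u\le\eta_k^2$. Since $1-G\le R_1$, we obtain $\|(1-G)P_u\|\le\eta_k$. By (6), for large $k$ and each $i$,
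$$\|E(uS_i)G\|_2\ge\|E(uS_i)GP_u\|_2\ge\|E(S_i)P\|_2-\eta_k\sqrt{K^nD}\ge\sqrt{D/16}.$$

Apply (P2) to $U_y$. It gives $i$ and $U'$ with $\sum_{u\in U'}E(uS_i)\le N_0$. Hence
$$N_0\operatorname{rk}G\ge\sum_{u\in U'}\|E(uS_i)G\|_2^2\ge\frac{|U_y|\,D}{192}.$$
We have $D\ge(k\lambda)^n/n!$ and $\int_{\mathcal F}|U_y|=\int_A\omega^n\ge\lambda^n/2$. By (8) and Fatou's lemma,
$$\liminf_{k\to\infty}k^{-2n}\operatorname{codim}V_k^{l}\ge c_1\lambda^{2n},\tag{9}$$
with $c_1>0$ independent of $\lambda$.

**Step 4: removing the twist.** Let $H\subset M$ be the preimage of a general hyperplane. It is smooth and invariant. For $a\ge1$, restriction to $H$ bounds $h_j(a)-h_j(a-1)$ by the dimension of the space of invariant sections of $\mathcal O(j)\otimes L^a$ on $\mathbb P(\Omega_M|_H)$.

This manifold has dimension $2n-2$ and a proper cocompact action. As in Lemma 1(a), the Bergman function of these sections is $O((j+a)^{2n-2})$. Integrating over a fundamental domain gives the same bound for their dimension. Hence
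$$h_j(a)\le h_j(0)+Ca(j+a)^{2n-2}.$$
Together with (1), this gives
$$\operatorname{codim}V_k^l\le\sum_{j<l}h_j(0)+C_2k^{2n}\lambda^{2n-1},$$
with $C_2$ independent of $\lambda$.

Fix $\lambda>2C_2/c_1$ and compare with (9). This proves the assertion for $l=(K+1)\lambda k$ with $k$ large. It follows for all large $l$ by monotonicity. ∎

## 6. Proof of Theorem A

The statement is birationally invariant. So we may assume that the Shafarevich map is a morphism $f:X\to B$ of projective manifolds, smooth outside a simple normal crossing divisor $\Sigma\subset B$. Let $\widetilde X\to X$ be the covering with group $\Gamma$.

Let $O\subset B$ be a small polydisc adapted to $\Sigma$. We claim that $\pi_1(f^{-1}O)$ has finite image in $\Gamma$. This group is a quotient of $\pi_1(f^{-1}(O\setminus\Sigma))$. The latter is an extension of $\pi_1(O\setminus\Sigma)=\mathbb Z^r$ by the image of the fundamental group of a smooth fibre, which has finite image in $\Gamma$.

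For each component of $\Sigma\cap O$, take a meridian of a divisor of $f^{-1}O$ dominating it. This meridian is trivial in $\pi_1(f^{-1}O)$, and it maps to a positive multiple of the corresponding generator of $\mathbb Z^r$. So the fibre group has finite index in $\pi_1(f^{-1}O)$, and the claim follows.

Each component of the preimage of $O$ in $\widetilde X$ is therefore proper over $O$. The Stein factorisations of these components glue to give
$$\widetilde X\to\widetilde B\to B.$$
Here $\widetilde B$ is normal and connected, and the first map is proper with connected fibres. The group $\Gamma$ acts properly on $\widetilde B$, with quotient $B$.

Let $M\to\widetilde B$ be the canonical resolution [BM]. The action lifts to a proper cocompact action on $M$. The resolution has an invariant relatively ample divisor, and a multiple of it descends to $M/\Gamma$. So $M/\Gamma$ is projective over $B$, hence projective. This provides the map $\pi$ of §2. The kernel of the action is finite, and the quotient of $\Gamma$ by this kernel has the packing property by Lemma 5.

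Take $x\in M$ over a very general point $b\in B$. Suppose that a positive-dimensional irreducible compact analytic set passes through $x$. Push it to $\widetilde B$ and pull it back to $\widetilde X$. The result has a compact irreducible component whose image in $X$ strictly contains $f^{-1}(b)$. The fundamental group of the normalisation of this image has finite image in $\Gamma$. This contradicts the defining property of $f$.

Theorem 6 therefore applies. The dominant equivariant meromorphic map $\widetilde X\dashrightarrow M$ is holomorphic outside codimension two. Pullback thus gives injections
$$H^0(M,S^j\Omega_M)^\Gamma\hookrightarrow H^0(X,S^j\Omega_X).$$
This proves the estimate. If $n=\dim X$, it gives $\limsup_jj^{1-2n}h^0(X,S^j\Omega_X)>0$, so $\Omega_X$ is big. ∎

## 7. Proof of Theorem C

By [BKT, Theorem 0.1], we may assume:

$(*)$ Every finite-dimensional complex representation of the fundamental group has finite image.

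By induction of representations, $(*)$ also holds for finite étale covers.

Since $\pi_1(X)$ does not have property (T), there is a nonzero harmonic 1-form with values in some flat unitary Hilbert bundle $\mathcal K$ [M1, KS]. By the Kähler identities, after conjugating $\mathcal K$ if necessary, $H^0(X,\Omega_X\otimes\mathcal K)\ne0$. It remains to apply the next proposition to $Y=\mathbb P(\Omega_X)$ and $L=\mathcal O(1)$.

**Proposition 7.** *Let $Y$ be a projective manifold satisfying $(*)$, and let $L$ be a line bundle on $Y$. If $H^0(Y,L\otimes\mathcal K)\neq0$ for some unitary representation $\mathcal K$ of $\pi_1(Y)$, then a positive power of $L$ has a nonzero section.*

*Proof.* For the conclusion, we may pass to finite étale covers (take norms), blow up, and subtract effective divisors from $L$.

**Step 1: a minimal section.** A section $\sigma$ defines an invariant, positive semidefinite, sesqui-holomorphic kernel $\langle\sigma(y),\sigma(y')\rangle$ on the universal cover $\widetilde Y$. Conversely, every such kernel comes from a section whose values span a dense subspace. The kernels with $\int_Y|\sigma|^2=1$ form a compact convex set, by Montel's theorem. An extreme point gives a section with $\mathcal K$ irreducible.

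Among all finite étale covers and all nonzero sections with irreducible $\mathcal K$, choose one minimising the generic rank $r$ of $\phi=[\sigma]:\widetilde Y\dashrightarrow\mathbb P(\mathcal K)$. The components of $\sigma$ generate a coherent ideal. After blowing up and subtracting a divisor, we may assume that $\sigma$ has no zeros.

Then $\theta=\phi^*\omega_{FS}$ is a smooth semipositive form in $c_1(L)$, of rank $r$ on a Zariski open set $Y^0$. By $(*)$, the group $H_1(Y,\mathbb Z)$ is finite, so numerically trivial line bundles are torsion. This settles the case $r=0$.

Let $r\ge1$. Then $\ker\theta$ is a holomorphic foliation on $Y^0$. Its local leaf spaces $T$ are embedded by $\phi$ and carry real-analytic Kähler metrics.

**Step 2: these metrics have no nonzero germs of holomorphic Killing fields.** On the connected set $\widetilde Y^0$, let $\widehat T\subset\mathcal K$ be the bundle of rank $r+1$ spanned by $\sigma$ and its first derivatives. Let $\mathfrak g$ be the real vector space of holomorphic sections $\tau$ of $L\otimes\widehat T$ satisfying
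$$\langle\tau(y),\sigma(y')\rangle=\langle\sigma(y),\tau(y')\rangle.\tag{10}$$

A solution on a small open set $O$ extends uniquely to $\widetilde Y^0$. Indeed, equations (10) with $y'\in O$ form a linear system for $\tau(y)$, holomorphic in $y$. It has rank $r+1$ everywhere, since $\sigma(O)$ spans a dense subspace. Its solvability is the vanishing of holomorphic minors, which holds on $O$ and hence everywhere.

Locally, trivialise $L$ so that $\sigma$ factors through $T$. By (10), so does $\tau$. Write $\tau=i(v+a)\sigma$, with $v$ a holomorphic vector field and $a$ a holomorphic function on $T$. By polarisation, (10) is equivalent to
$$(v+\bar v)\log|\sigma|^2=-a-\bar a.$$
Such an $a$ exists locally exactly when $v+\bar v$ preserves $\theta$. So $\mathfrak g/\mathbb R\sigma$ is the space of germs of holomorphic Killing fields at any point of $T$. In particular, $\mathfrak g$ is finite-dimensional.

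By $(*)$, a normal subgroup $\pi'\subset\pi_1(Y)$ of finite index fixes $\mathfrak g$ pointwise. For $\tau\in\mathfrak g$, equation (10) shows that $\sigma(y)\mapsto\tau(y)$ defines a densely defined symmetric operator. Its closure $\Lambda$ commutes with $\pi'$.

The commutant of $\pi'$ is finite-dimensional, because $\mathcal K$ is irreducible under $\pi_1(Y)$. It contains the injective operator $(1+\Lambda^*\Lambda)^{-1}$, which is therefore invertible. So $\Lambda$ is bounded and self-adjoint, and has finite spectrum.

Project $\sigma$ to a $\pi'$-irreducible subspace of an eigenspace of $\Lambda$. This gives a section $\sigma'\neq0$ with $i(v+a)\sigma'=c\,\sigma'$ for a constant $c$. The map $[\sigma']$ factors through $T$ and is constant along $v$. Minimality of $r$ forces $v=0$.

**Step 3: the leaves are algebraic.** Choose $p\in\widetilde Y^0$ such that the only elements of $\pi_1(Y)$ fixing $\phi(p)$ act as scalars on $\mathcal K$. This excludes only countably many proper analytic subsets. We claim that a small transversal $T$ through $p$ meets each leaf in $Y^0$ at most once.

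Otherwise there are points $p_j\ne q_j$ of $T$ tending to $p$, and holonomy germs $g_j$ with $g_j(p_j)=q_j$. These germs are holomorphic isometries, and $\phi\circ g_j=\gamma_j\circ\phi$ for some $\gamma_j\in\pi_1(Y)$. By real analyticity, the formula $\exp_{q_j}\circ\,dg_j\circ\exp_{p_j}^{-1}$ extends them, with these properties, to a fixed ball around $p$. Pass to a convergent subsequence.

No sequence of holomorphic isometries $k_j\ne\mathrm{id}$ of a fixed ball into $T$ can tend to the identity. To see this, divide $k_j-\mathrm{id}$, in coordinates, by the norm of its 1-jet at $p$. An isometry depends smoothly on its 1-jet through the exponential map, so a subsequence would converge to a nonzero holomorphic Killing field.

Applying this to $g_{j+1}^{-1}g_j$ shows that $g_j$ is eventually constant, and hence fixes $p$. Then $\gamma_j$ acts as a scalar and $p_j=q_j$. This contradiction proves the claim.

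Let $\alpha$ be a Kähler form on $Y$. Since $\int_Y\theta^r\wedge\alpha^{\dim Y-r}<\infty$, the claim and Fubini's theorem show that almost every leaf through $T$ has finite volume. Such a leaf has finitely many plaques in each small flow box, so it is closed in $Y^0$. Its closure in $Y$ is algebraic, by the theorems of Bishop and Chow.

The Chow variety has countably many components, so the foliation is algebraically integrable. After blowing up, it is given by a morphism $f:Y\to Z$ with connected fibres and $\dim Z=r$.

**Step 4: descent.** The bundle $L$ is nef and numerically trivial on the general fibre of $f$. Such a bundle is, after birational modification of $Y$ and $Z$, numerically equivalent to $f^*N$ for a nef $\mathbb Q$-divisor $N$ [Le]. Since $\int_Y\theta^r\wedge\alpha^{\dim Y-r}>0$, we have $N^r>0$, so $N$ is big.

Thus $L$ is numerically equivalent to an effective $\mathbb Q$-divisor. Numerically trivial line bundles on $Y$ are torsion, so a positive power of $L$ has a nonzero section. ∎
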